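\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hrw}{h_{\mathrm{RW}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}
\title{Dimension of Furstenberg measures for semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

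\begin{abstract}
Let $\nu$ be the stationary measure, on the Furstenberg boundary $G/P$, of a finitely supported Zariski dense random walk on a real semisimple Lie group $G$. We prove that, under a Diophantine condition, $\dim\nu$ equals the Lyapunov dimension determined by the random walk entropy and the Lyapunov vector. For simple $G$, the condition holds whenever the walk takes place in a discrete subgroup or has algebraic entries.

There is no restriction on the rank of $G$ or on the dimensions of its root spaces. Thus the result applies to $\mathrm{SL}(d,\mathbb{C})$, $\mathrm{SU}(p,q)$, $\mathrm{SO}(p,q)$ and the other non-split groups. We deduce that the limit set in $G/P$ of a Zariski dense $P$-Anosov subgroup has Hausdorff dimension equal to its affinity exponent.
\end{abstract}
\maketitle

\section{Introduction and the main result}

\subsection{Setup and background}

Let $G$ be a connected semisimple real Lie group with trivial center and no compact factors. Fix a maximal compact subgroup $K$, a Cartan subspace $\mathfrak{a}$ with closed Weyl chamber $\mathfrak{a}^{+}$, and the corresponding minimal parabolic subgroup $P$. Let $\Sigma$ be the set of positive restricted roots, and let $m_{\alpha}$ be the multiplicity of $\alpha\in\Sigma$. The Cartan projection $\kappa:G\to\mathfrak{a}^{+}$ is defined by $g\in Ke^{\kappa(g)}K$. We give the Furstenberg boundary $G/P$ any Riemannian metric. Its dimension is $\sum_{\alpha}m_{\alpha}$.

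Let $\mu$ be a finitely supported probability measure on $G$. We always assume that $\mu$ is Zariski dense, meaning that its support generates a subgroup which is dense in the real Zariski topology. There is then exactly one probability measure $\nu$ on $G/P$ with $\mu*\nu=\nu$, the Furstenberg measure of $\mu$. By a theorem of Rapaport \cite{Ra1}, the local dimension of $\nu$ exists and is constant almost everywhere. Our aim is to compute this constant, which is denoted by $\dim\nu$.

Let $g_{1},g_{2},\dots$ be independent with law $\mu$, and set $W_{n}:=g_{1}\cdots g_{n}$. The random walk entropy and the Lyapunov vector are
\[
\hrw:=\lim_{n}\tfrac{1}{n}H(W_{n})\qquad\text{and}\qquad\sigma:=\lim_{n}\tfrac{1}{n}\E\,\kappa(W_{n}).
\]
The numbers $\chi_{\alpha}:=\alpha(\sigma)$, $\alpha\in\Sigma$, are positive. They are the rates at which $W_{n}$ contracts $G/P$. For $0\le s\le\dim G/P$ and $v\in\mathfrak{a}^{+}$, set
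\[
\psi_{s}(v):=\min\Big\{\sum_{\alpha\in\Sigma}x_{\alpha}\alpha(v)\::\:0\le x_{\alpha}\le m_{\alpha}\text{ and }\sum_{\alpha\in\Sigma}x_{\alpha}=s\Big\}.
\]
The Lyapunov dimension of $\mu$ is
\[
\dim_{L}\mu:=\max\{s\::\:\psi_{s}(\sigma)\le\hrw\}.
\]
It is the dimension obtained by spending the entropy on the least contracted directions first. A covering argument gives $\dim\nu\le\dim_{L}\mu$. Whether equality holds is the version for random matrix products of the Kaplan--Yorke problem; see Ledrappier and Lessa \cite{LL} and Li, Pan and Xu \cite{LPX}.

When $\Sigma$ consists of a single root, the action on $G/P$ is conformal, and for discrete subgroups the equality goes back to Ledrappier \cite{Le}. Discreteness was relaxed to a Diophantine condition by Hochman and Solomyak \cite{HSo} for $\mathrm{SL}(2,\mathbb{R})$, and by Rapaport and Ren \cite{RR} for $\mathrm{SL}(2,\mathbb{C})$. When there are several roots, the problem is nontrivial already for discrete subgroups. The group $\mathrm{SL}(3,\mathbb{R})$ was treated in \cite{LPX}, with the Furstenberg entropy in place of $\hrw$.

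\subsection{The main result}

Each simple factor of $G$ is given a left-invariant Riemannian metric.

\begin{defn}\label{def:dio}
The measure $\mu$ is called Diophantine if there is $c>0$ with the following property. For infinitely many $n$, the projections of any two distinct elements of $\supp\mu^{*n}$ to any simple factor of $G$ are at distance at least $c^{n}$.
\end{defn}

\begin{rem*}
For simple $G$ this is the usual exponential separation. It holds if $\supp\mu$ lies in a discrete subgroup, and also if the matrices $\Ad(g)$, $g\in\supp\mu$, have algebraic entries in some basis (see \cite[Lemma 6.1]{HSo}).
\end{rem*}

\begin{thm}\label{thm:main}
If $\mu$ is finitely supported, Zariski dense and Diophantine, then
\[
\dim\nu=\dim_{L}\mu.
\]
\end{thm}

Groups with finite center are covered by passing to the adjoint group. For instance, if $\lambda_{1}>\dots>\lambda_{d}$ are the Lyapunov exponents of a walk on $\mathrm{SL}(d,\mathbb{C})$ which satisfies the assumptions, then its Furstenberg measure on the variety of complete flags has dimension
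\[
\max\Big\{\sum_{i<j}x_{ij}\::\:0\le x_{ij}\le2\text{ and }\sum_{i<j}x_{ij}(\lambda_{i}-\lambda_{j})\le\hrw\Big\}.
\]
Coincidences among the numbers $\chi_{\alpha}$ are allowed. We do not treat partial flag varieties, and we do not remove the Diophantine condition.

A finitely generated subgroup $\Gamma<G$ is $P$-Anosov if there is $c>0$ such that $\alpha(\kappa(\gamma))\ge c|\gamma|-c^{-1}$ for all $\alpha\in\Sigma$ and $\gamma\in\Gamma$, where $|\gamma|$ is the word length. Write $\gamma=k_{\gamma}e^{\kappa(\gamma)}l_{\gamma}$ with $k_{\gamma},l_{\gamma}\in K$. The limit set $\Lambda_{\Gamma}\subset G/P$ is the set of limit points of $k_{\gamma}P$ as $|\gamma|\to\infty$. The affinity exponent $s_{\Gamma}$ is the supremum of the $s\le\dim G/P$ for which $\sum_{\gamma}e^{-\psi_{s}(\kappa(\gamma))}$ diverges.

\begin{cor}\label{cor:anosov}
If $\Gamma<G$ is Zariski dense and $P$-Anosov, then $\dim_{H}\Lambda_{\Gamma}=s_{\Gamma}$.
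\end{cor}

\subsection{Additional related results}

The corresponding problem for planar self-affine measures was solved by B\'ar\'any, Hochman and Rapaport \cite{BHR} and by Hochman and Rapaport \cite{HR}. Very recently, Li, Pan and Zhang \cite{LPZ} solved it in every dimension, for Zariski dense linear parts and under the strong open set condition. Their projection theorem assumes a simple Lyapunov spectrum and rests on a one-dimensional entropy increase theorem. In our setting each $\chi_{\alpha}$ occurs with multiplicity at least $m_{\alpha}$, so the spectrum is never simple when $G$ is not split.

The Riemannian dimension of limit sets of complex hyperbolic groups was studied by Dufloux \cite{Du}. The use of an affinity exponent to bound the dimension of Anosov limit sets from above is due to Pozzetti, Sambarino and Wienhard \cite{PSW}. For $\mathrm{SL}(3,\mathbb{R})$, a matching lower bound was obtained in \cite{JLPX,LPX} from a variational principle, and Corollary \ref{cor:anosov} is derived in the same way.

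For self-similar measures on the line, the separation assumption has now been removed \cite{KK,OA}. These results are not used here.

\subsection{About the proof}\label{subsec:about}

Set $A:=\exp\mathfrak{a}$, let $\fu_{\alpha}$ be the root space of $-\alpha$, and let $U$ be the unipotent group with Lie algebra $\fu:=\bigoplus_{\alpha\in\Sigma}\fu_{\alpha}$. Write $\alpha\preceq\beta$ if $\fu_{\beta}$ lies in the ideal of $\fu$ generated by $\fu_{\alpha}$. We call $I\subset\Sigma$ a lower set if $\alpha\preceq\beta\in I$ implies $\alpha\in I$. In that case $J_{I}:=\exp\bigoplus_{\alpha\notin I}\fu_{\alpha}$ is normal in $UA$, and we set
\[
U_{I}:=U/J_{I},\qquad S_{I}:=UA/J_{I},\qquad\chi(I):=\sum_{\alpha\in I}m_{\alpha}\chi_{\alpha}.
\]
Given a starting point $k\in K$, the Iwasawa decomposition $G=UAK$ yields
\begin{equation}\label{eq:iwasawa}
kW_{n}=u_{n}a_{n}k_{n}.
\end{equation}
Let $s_{n}$ be the image of $u_{n}a_{n}$ in $S_{I}$. When $k$ is drawn from a stationary measure of the Markov chain $(k_{n})$, the entropy of $s_{n}$ at unit scale, given $k$, grows linearly in $n$. We denote the rate by $h_{I}$ (see Proposition \ref{prop:hI}). Theorem \ref{thm:main} is a consequence of the following formula.

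\begin{thm}\label{thm:formula}
If $\mu$ is Diophantine, then $h_{I}=\min\{\hrw,\chi(I)\}$ for every lower set $I$.
\end{thm}

The proof is by induction on $I$. An induction over sets of coordinates was used for diagonal self-affine measures by Rapaport \cite{Ra2}. The inductive step is an entropy increase argument, of the kind introduced by Hochman \cite{Ho} and developed in \cite{BHR,HR,RR}.

Suppose that $h_{I}<\hrw$. Then exponentially many values of $W_{n}$ give almost the same pair $(s_{n},k_{n})$. We continue all of them with the same increments. They drift apart, and after a suitable time they differ essentially by translations in
\[
\fz:=\bigoplus_{\beta\text{ maximal in }I}\fu_{\beta}.
\]
This is a form of the exponential drift of Benoist and Quint \cite{BQ11}. Since $\fz$ is central in $U_{I}$, we are led to ordinary convolutions. Theorem \ref{thm:increase} shows that they increase entropy unless $h_{I}=\chi(I)$.

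The obstacle to such an increase is that the distribution of $s_{n}$ might already be uniform along some line in $\fz$. One needs a definite gain of entropy along every line. For $\mathrm{SL}(2,\mathbb{C})$, Rapaport and Ren \cite[Section 4]{RR} obtain this gain from the rotation part of the derivative cocycle (compare also \cite{HSh}). Proposition \ref{prop:segments} extends their estimate to all $G$. For lines inside a root space we use a theorem of Guivarc'h and Raugi \cite{GR} on the rotation part. All other lines are pushed towards the root spaces by the fluctuations of $a_{n}$.

\subsubsection*{Structure of the paper}
Section \ref{sec:prelim} fixes notation and collects the facts that we quote. The rates $h_{I}$ are constructed in Section \ref{sec:uniform}. The gain along lines is proved in Section \ref{sec:segments}, and the entropy increase theorem in Section \ref{sec:increase}. Section \ref{sec:main} contains the proofs of the results stated above.

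\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}

Logarithms are natural. We write $\chi_{-}:=\min_{\alpha}\chi_{\alpha}$, $\chi_{+}:=\max_{\alpha}\chi_{\alpha}$ and $A^{+}:=\exp\mathfrak{a}^{+}$. Constants implicit in $O(\cdot)$ depend only on $G$ and $\mu$. An event holds with high probability if its probability is $1-o(1)$. All estimates are uniform in the starting point $k$.

By \eqref{eq:iwasawa},
\begin{equation}\label{eq:cocycle}
u_{n+j}a_{n+j}=u_{n}a_{n}u_{j}'a_{j}'\qquad\text{and}\qquad s_{n+j}=s_{n}s_{j}',
\end{equation}
where primes refer to the walk that starts at $k_{n}$ and has increments $g_{n+1},g_{n+2},\dots$. In particular, the steps $s_{n}^{-1}s_{n+1}$ are uniformly bounded.

\subsection{Algebraic notation}

Let $\iota$ be the Cartan involution of the Lie algebra $\fg$ of $G$. We use the associated inner product on $\fg$, and write $\pr_{\alpha}$ for the orthogonal projection onto $\fu_{\alpha}$. Let $M$ be the centralizer of $A$ in $K$, with identity component $M^{0}$ and Lie algebra $\mathfrak{m}$. The next fact is due to Kostant.

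\begin{lem}\label{lem:kostant}
If $m_{\alpha}>1$, then $M^{0}$ is transitive on the unit sphere of $\fu_{\alpha}$.
\end{lem}

\begin{proof}
Let $0\ne X\in\fu_{\alpha}$, and let $Y\in\fu_{\alpha}$ be orthogonal to $X$ and to $[\mathfrak{m},X]$. Then $[\iota X,Y]$ belongs to $\mathfrak{m}\oplus\mathfrak{a}$ and is orthogonal to it, so it vanishes. For the copy of $\mathfrak{sl}_{2}$ generated by $X$ and $\iota X$, the vector $Y$ has weight $2$ and is killed by the lowering operator. Hence $Y=0$, and so the $M^{0}$-orbits in the sphere are open.
\end{proof}

Consequently, every $MA$-invariant subspace of $\fu$ is a sum of root spaces. In particular, the ideal generated by $\fu_{\alpha}$ is $\bigoplus_{\beta\succeq\alpha}\fu_{\beta}$. If $\alpha\prec\beta$, then $\beta-\alpha$ is a nonempty sum of positive roots, and so
\begin{equation}\label{eq:gap}
\chi_{\beta}\ge\chi_{\alpha}+\chi_{-}.
\end{equation}

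Let $I$ be a lower set. We identify the Lie algebra of $U_{I}$ with $\bigoplus_{\alpha\in I}\fu_{\alpha}$. The subspace $\fz$ from Section \ref{subsec:about} is central in it. We give $S_{I}$ the left-invariant Riemannian metric $d$ defined by the inner product. Conjugation by an element of $M$ is an isometry of $S_{I}$, and conjugation by an element of $A^{+}$ is $1$-Lipschitz.

On the open set $UP\subset G$, define $\pi_{I}:UP\to U_{I}$ by $\pi_{I}(up):=uJ_{I}$. When $I=\{\alpha:\alpha\preceq\beta\}$ we write $\pi_{\beta}$ for $\pi_{I}$. Finally, set
\[
\fh_{\beta}:=\{Z\in\fg\::\:\pr_{\beta}\Ad(u^{-1})Z=0\text{ for all }u\in U\}.
\]

\begin{lem}\label{lem:h}
Let $\beta\in\Sigma$.
\begin{enumerate}
\item If $Z\in\fh_{\beta}$ and $e^{\tau Z}g\in UP$ for $0\le\tau\le1$, then $\pi_{\beta}(e^{Z}g)=\pi_{\beta}(g)$.
\item There is a parabolic subgroup $Q_{\beta}\ne G$ which contains $MAU$, $\exp\fh_{\beta}$, and all simple factors of $G$ except one.
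\end{enumerate}
\end{lem}

\begin{proof}
The space $\fh_{\beta}$ is $MAU$-invariant. If it meets $\fu_{\alpha}$ nontrivially, then it contains the ideal generated by $\fu_{\alpha}$, which forces $\alpha\not\preceq\beta$. Thus $\fh_{\beta}$ is contained in $\mathrm{Lie}(P)\oplus\bigoplus_{\alpha\not\preceq\beta}\fu_{\alpha}$. This space is the kernel of the differential of $\pi_{\beta}$ at the identity, and it is contained in $\ker\pr_{\beta}$. For small $\tau$ we have
\[
\pi_{\beta}(e^{\tau Z}up)=\pi_{\beta}(u)\,\pi_{\beta}\big(e^{\tau\Ad(u^{-1})Z}\big).
\]
Hence $Z\in\fh_{\beta}$ if and only if the right-invariant vector field of $Z$ annihilates $\pi_{\beta}$ on $UP$. This proves (1), and shows that $\fh_{\beta}$ is a subalgebra.

Let $\fg'$ be the simple ideal containing $\fu_{\beta}$. Then $\fh_{\beta}$ contains the other simple ideals but not $\fg'$. If $\fh_{\beta}\cap\fg'\ne0$, let $Q_{\beta}$ be the normalizer of $\fh_{\beta}$. Otherwise, let $Q_{\beta}$ be generated by $MAU$ and the other simple factors.
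\end{proof}

\subsection{Results on random products}

The vector $\log a_{n}$ is the Iwasawa cocycle of the transposed walk. Likewise, $(k_{n})$ is the transposed walk on $G/AN\cong K$, where $N$ is the unipotent radical of $P$. The group $M$ acts on $K$ from the left, and replacing $k$ by $mk$ replaces $(s_{n},k_{n})$ by $(ms_{n}m^{-1},mk_{n})$.

For each proper parabolic subgroup $Q$, we realize $G/Q$ as the closed orbit in $\mathbb{P}(V)$ for an irreducible proximal representation $V$ of $G$. The following facts are known consequences of Zariski density.

\begin{enumerate}
\item[(R1)] For each $\epsilon>0$ there is $c>0$ such that $\mathbb{P}\{|\log a_{n}-n\sigma|>\epsilon n\}\le c^{-1}e^{-cn}$ for all $n$ and $k$. See \cite[Chapters 10 and 13]{BQ}.
\item[(R2)] Uniformly in $k$, the law of $(\log a_{n}-n\sigma)/\sqrt{n}$ converges to a Gaussian law whose support is $\mathfrak{a}$. See \cite[Chapter 13]{BQ}.
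\item[(R3)] All stationary measures of the chain $(k_{n})$ have the same image in $M\backslash K$, and only finitely many of them are ergodic. See \cite{GR}, and also \cite{BQ14}. As $M^{0}$ is connected and permutes the ergodic ones, every stationary measure is $M^{0}$-invariant.
\item[(R4)] Let $\nu'$ be the stationary measure on $G/Q$ of $\mu$, or of the image of $\mu$ under inversion. For each $j\ge1$ there is $c>0$ such that
\[
\nu'\big\{|p|\le r\sup\nolimits_{G/Q}|p|\big\}\le c^{-1}r^{c}\quad\text{for all }r>0.
\]
Here $p$ is any homogeneous polynomial of degree $j$ on $V$ that does not vanish identically on $G/Q$, and it is evaluated on unit vectors.
\item[(R5)] The measure $\nu$ is exact dimensional, by \cite[Theorem 1.1]{Ra1} applied in $\mathbb{P}(V)$. Hence its entropy at scale $r$ is $(\dim\nu+o(1))\log(1/r)$, by \cite{Yo}.
\end{enumerate}

For $j=1$, (R4) is Guivarc'h's regularity theorem \cite[Theorem 14.1]{BQ}. For general $j$, apply that theorem in the span of the vectors $v^{\otimes j}$ with $\mathbb{R}v\in G/Q$, which is again irreducible and proximal. In particular, $\nu$ gives no mass to proper Zariski closed subsets of $G/P$.

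\begin{lem}\label{lem:track}
The following hold uniformly in $k$.
\begin{enumerate}
\item We have $\max_{j\le n}|\log a_{j}-j\sigma|=o(n)$, with high probability and in mean.
\item The variable $\sup_{n}|\log u_{n}|$ is tight, and $u_{n}$ converges almost surely to a limit $u_{\infty}$.
\item With high probability, $|\log(u_{n}^{-1}u_{j})|\le e^{-n\chi_{-}+o(n)}$ for all $n\le j\le\infty$.
\item The law of $u_{\infty}P$ is $k\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from (R1), since the steps are bounded. The element $u_{j}^{-1}u_{j+1}$ is the conjugate by $a_{j}$ of a bounded element. By (R1), outside an event of probability $O(e^{-cn})$ it has size $O(e^{-j\chi_{-}/2})$ for all $j\ge n$. This gives (2). Part (3) follows from (1), (2) and \eqref{eq:cocycle}.

For (4), let $\zeta$ have law $\nu$ and be independent of the walk. By (R4), the point $k_{n}\zeta$ is tight in the open cell $UP/P$. Hence $kW_{n}\zeta=u_{n}a_{n}k_{n}\zeta$, which has law $k\nu$, tends to $u_{\infty}P$ in probability.
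\end{proof}

\subsection{Entropy}

Using a maximal $1$-separated set, partition $S_{I}$ into Borel cells, each containing an open ball of radius $1/2$ and contained in a ball of radius $1$. Let $[x]$ denote the cell of $x$. A ball of radius $R$ meets $e^{O(1+R)}$ cells. Besides the chain rule and the concavity of conditional entropy, we use the following three facts, often without comment. Here $\cA$ is a $\sigma$-algebra.

\begin{enumerate}
\item[(H1)] If $X'$ is $\cA$-measurable, then $H([X]\mid\cA)=O(1+\E\,d(X,X'))$.
\item[(H2)] If $y$ is $\cA$-measurable, then given $\cA$, each of $[X]$ and $[yX]$ determines the other up to $O(1)$ possibilities. The same holds for $[X]$ and $[mXm^{-1}]$, where $m\in M$.
\item[(H3)] Suppose that, given $\cA$, a discrete variable $Y$ takes $e^{O(n)}$ values. If with high probability $Y$ lies in an $\cA$-measurable set of at most $e^{cn+o(n)}$ values, then $H(Y\mid\cA)\le cn+o(n)$.
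\end{enumerate}

To see (H1), reveal first the integer part of $d(X,X')$ and then the cell. Fact (H2) holds because the maps involved are isometries, and (H3) is Fano's inequality.

We shall also need to count cells. Let $\vol$ be Haar measure on $U_{I}$, which is Lebesgue measure in exponential coordinates. Set $B_{n}:=\{u\in U_{I}:|\log u|\le e^{-n\chi_{-}/2}\}$.

\begin{lem}\label{lem:count}
Let $E\subset U_{I}$ be compact. The set of all $ua$ with $u\in E$ and $|\log a-n\sigma|\le o(n)$ meets at most $e^{n\chi(I)+o(n)}\vol(EB_{n})$ cells.
\end{lem}

\begin{proof}
At the cost of a factor $e^{o(n)}$ we may fix $a$. Take a maximal set of $u\in E$ for which the points $ua$ are $1$-separated, and let $B$ be a small fixed neighborhood of the identity in $U_{I}$. The sets $u\cdot aBa^{-1}$ are disjoint, lie in $EB_{n}$, and have volume $e^{-n\chi(I)+o(n)}$.
\end{proof}

\section{Uniform entropy bounds}\label{sec:uniform}

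Fix a lower set $I$. Let $\mathcal{M}(\fz)$ be the set of compactly supported probability measures on $\fz$. Given $\theta\in\mathcal{M}(\fz)$ and $k\in K$, let $z$ have law $\theta$ and be independent of the walk started at $k$. Define
\[
F_{n}(k):=H([s_{n}]),\qquad F_{n}(\theta,k):=H([e^{z}s_{n}]),\qquad\Phi_{n}(\theta,k):=H([e^{z}s_{n}]\mid[e^{z}]).
\]

\subsection{Basic properties}

Both $F_{n}$ and $\Phi_{n}$ are concave in $\theta$, and by (H2) they change by $O(1)$ when $\theta$ is translated. Therefore
\begin{equation}\label{eq:trivial}
F_{n}(\theta,k)\ge\Phi_{n}(\theta,k)\ge F_{n}(k)-O(1).
\end{equation}
If $\supp\theta$ has diameter at most $1$, then $\Phi_{n}(\theta,k)=F_{n}(\theta,k)+O(1)$. Also by (H2),
\begin{equation}\label{eq:equiv}
F_{n}(\Ad(m)\theta,mk)=F_{n}(\theta,k)+O(1)\quad\text{for }m\in M.
\end{equation}
Moreover, $F_{n}$ and $\Phi_{n}$ are continuous up to a bounded error. That is, if $k$ and $z$ are perturbed by amounts which are small enough in terms of $n$, then $e^{z}$ and $e^{z}s_{n}$ move by at most $1$, and so both quantities change by $O(1)$.

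The next lemma is a version of an inequality of Kaimanovich and Vershik \cite{KV}.

\begin{lem}\label{lem:KV}
For $\theta_{1},\dots,\theta_{q}\in\mathcal{M}(\fz)$,
\[
\sum_{i=1}^{q}F_{n}(\theta_{i},k)\ge F_{n}(\theta_{1}*\dots*\theta_{q},k)+(q-1)F_{n}(k)-O(q).
\]
\end{lem}

\begin{proof}
By induction it is enough to take $q=2$. Let $z_{1},z_{2}$ have laws $\theta_{1},\theta_{2}$ and be independent of each other and of the walk. The pair $(z_{2},[e^{z_{1}}s_{n}])$ determines $[e^{z_{1}+z_{2}}s_{n}]$ up to $O(1)$ possibilities. Writing $\mathrm{I}$ for mutual information, we get
\[
\mathrm{I}(z_{1};[e^{z_{1}+z_{2}}s_{n}])\le\mathrm{I}(z_{1};[e^{z_{1}}s_{n}])+O(1).
\]
By (H2), up to $O(1)$ the left side is $F_{n}(\theta_{1}*\theta_{2},k)-F_{n}(\theta_{2},k)$ and the right side is $F_{n}(\theta_{1},k)-F_{n}(k)$.
\end{proof}

\subsection{A multiscale inequality}

The following lemma plays the role of the local entropy averages of \cite{HSh}.

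\begin{lem}\label{lem:multi}
There is a sequence $\epsilon_{\ell}\to0$ such that for all $n,\ell\ge1$, $k\in K$ and $\theta\in\mathcal{M}(\fz)$,
\[
F_{n}(\theta,k)\ge\frac{1}{\ell}\sum_{t=0}^{n-1}\E\,\Phi_{\ell}\big(\Ad(a_{t}^{-1})\theta,k_{t}\big)-\epsilon_{\ell}n-O(\ell).
\]
\end{lem}

\begin{proof}
Set $X_{t}:=e^{z}s_{t}$. Since $\fz$ is central in $U_{I}$, we have $X_{t}=s_{t}\exp(\Ad(a_{t}^{-1})z)$. Also $X_{t+\ell}=X_{t}s_{\ell}'$, where $s_{\ell}'$ comes from the walk started at $k_{t}$. Conditioning further on $g_{1},\dots,g_{t}$ and using (H2),
\[
H([X_{t+\ell}]\mid[X_{t}])\ge\E\,\Phi_{\ell}\big(\Ad(a_{t}^{-1})\theta,k_{t}\big)-O(1).
\]

Next we claim that
\begin{equation}\label{eq:back}
H([X_{t}]\mid[X_{t+\ell}])=o(\ell).
\end{equation}
Let $y$ be the center of the cell $[X_{t+\ell}]$. Conjugation by $e^{\ell\sigma}$ is $1$-Lipschitz, so
\[
d(X_{t},ye^{-\ell\sigma})\le d(1,s_{\ell}'e^{-\ell\sigma})+1.
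\]
The right side is always $O(\ell)$, and by Lemma \ref{lem:track} it is $o(\ell)$ with high probability. Thus \eqref{eq:back} follows from (H1).

The difference of the two conditional entropies above is $H([X_{t+\ell}])-H([X_{t}])$. The sum of these differences over $0\le t<n$ is at most
\[
\sum_{t=n}^{n+\ell-1}H([X_{t}])\le\ell\big(F_{n}(\theta,k)+O(\ell)\big),
\]
which proves the lemma.
\end{proof}

Every weak limit of the averaged laws $\frac{1}{n}\sum_{t<n}\mathrm{law}(k_{t})$ is stationary, even if the starting point varies with $n$. Consequently, if a Borel function $\phi$ on $K$ is within $O(1)$ of a continuous function, then for all large $n$ and all $k$,
\begin{equation}\label{eq:average}
\frac{1}{n}\sum_{t<n}\E\,\phi(k_{t})\ge\inf_{\lambda\text{ stationary}}\int\phi\,d\lambda-O(1).
\end{equation}
By a partition of unity, this applies to $\phi=F_{\ell}(\theta,\cdot)$.

\begin{prop}\label{prop:hI}
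There is a number $h_{I}\le\min\{\hrw,\chi(I)\}$ such that $\int F_{n}\,d\lambda=h_{I}n+o(n)$ for every stationary measure $\lambda$ on $K$, and
\[
\inf_{k\in K}F_{n}(k)\ge h_{I}n-o(n).
\]
Moreover, $h_{I'}\le h_{I}$ for every lower set $I'\subset I$.
\end{prop}

\begin{proof}
By (R3) and \eqref{eq:equiv}, the integral $f(\ell):=\int F_{\ell}\,d\lambda$ is independent of $\lambda$ up to $O(1)$. Let $h_{I}:=\limsup_{\ell}f(\ell)/\ell$. Lemma \ref{lem:multi} with $\theta=\delta_{0}$, together with \eqref{eq:average}, gives
\[
\liminf_{n}\inf_{k}\tfrac{1}{n}F_{n}(k)\ge f(\ell)/\ell-\epsilon_{\ell}-O(1/\ell)
\]
for every $\ell$. This proves the two asymptotic statements.

We have $h_{I}\le\hrw$ because $s_{n}$ is a function of $W_{n}$, and $h_{I}\le\chi(I)$ by Lemmas \ref{lem:track} and \ref{lem:count} and (H3). The last assertion holds because the quotient map $S_{I}\to S_{I'}$ is Lipschitz.
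\end{proof}

\section{Entropy of convolutions with segments}\label{sec:segments}

In this section and the next one we assume that
\begin{equation}\label{eq:star}
h_{I}<\chi(I),\quad\text{and}\quad h_{I\setminus\{\beta\}}=\chi(I\setminus\{\beta\})\text{ for every maximal }\beta\in I.
\end{equation}
Set $\eta:=(\chi(I)-h_{I})/\dim U$. For $z\in\fz$, let $\rho_{z}$ be the uniform probability measure on the segment from $0$ to $z$.

\begin{prop}\label{prop:segments}
Uniformly in $k\in K$ and in unit vectors $z\in\fz$,
\[
F_{n}(\rho_{z},k)\ge(h_{I}+\eta-o(1))n.
\]
\end{prop}

We first observe that longer segments are at least as good as unit ones:
\begin{equation}\label{eq:long}
\Phi_{\ell}(\rho_{xz},k)\ge F_{\ell}(\rho_{z},k)-O(1)\quad\text{for }|z|=1\text{ and }x\ge1.
\end{equation}
Indeed, $\rho_{z}$ is an average of $2^{i}$ translates of $\rho_{2^{-i}z}$, so $\Phi_{\ell}(\rho_{2^{-i}z},k)\ge F_{\ell}(\rho_{z},k)-O(1+i)$ for $i\ge0$. Now cut $[0,x]$ into $\lfloor x\rfloor$ unit intervals and further intervals of distinct lengths $2^{-i}$, and use concavity.

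\subsection{Directions inside a root space}

\begin{lem}\label{lem:root}
Proposition \ref{prop:segments} holds for unit vectors $z\in\fu_{\beta}$, where $\beta$ is maximal in $I$.
\end{lem}

\begin{proof}
Write $m:=m_{\beta}$. Complete $z=z_{1}$ to an orthonormal basis $z_{1},\dots,z_{m}$ of $\fu_{\beta}$. Let $w$ have law $\rho:=\rho_{z_{1}}*\dots*\rho_{z_{m}}$, the uniform measure on a unit cube, and be independent of the walk.

The images of $e^{w}s_{\ell}$ and $s_{\ell}$ in $S_{I\setminus\{\beta\}}$ coincide. The cell of this image is a function of $s_{\ell}$, and $[e^{w}s_{\ell}]$ determines it up to $O(1)$ possibilities. By Proposition \ref{prop:hI} and \eqref{eq:star}, it follows that
\[
F_{\ell}(\rho,k)\ge\chi(I\setminus\{\beta\})\ell-o(\ell)+H([e^{w}s_{\ell}]\mid s_{\ell}).
\]
Given $s_{\ell}$, the point $e^{w}s_{\ell}=s_{\ell}\exp(\Ad(a_{\ell}^{-1})w)$ lies in any one cell with probability $O(e^{-m\beta(\log a_{\ell})})$. Hence the last term is at least $m\chi_{\beta}\ell-o(\ell)$, and so $F_{\ell}(\rho,k)\ge\chi(I)\ell-o(\ell)$. By Lemma \ref{lem:KV},
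\[
\frac{1}{m}\sum_{i=1}^{m}F_{\ell}(\rho_{z_{i}},k)\ge\frac{\chi(I)+(m-1)h_{I}}{m}\,\ell-o(\ell)\ge(h_{I}+\eta)\ell-o(\ell).
\]

Let $\lambda$ be stationary. By Lemma \ref{lem:kostant}, (R3) and \eqref{eq:equiv}, the $m$ summands have the same $\lambda$-integral up to $O(1)$. Thus, uniformly in $z$ and $\lambda$,
\begin{equation}\label{eq:mean}
\int F_{\ell}(\rho_{z},k)\,d\lambda(k)\ge(h_{I}+\eta)\ell-o(\ell).
\end{equation}

Fix $\ell$ and apply Lemma \ref{lem:multi} to $\rho_{z}$. With probability tending to $1$ as $t\to\infty$ we have $a_{t}\in A^{+}$, and then $\Ad(a_{t}^{-1})z=xz$ for some $x\ge1$. By \eqref{eq:long}, \eqref{eq:average} and \eqref{eq:mean},
\[
\liminf_{n}\inf_{k,z}\tfrac{1}{n}F_{n}(\rho_{z},k)\ge h_{I}+\eta-o(1),
\]
where the error tends to $0$ as $\ell\to\infty$. The infimum over $z$ is justified because, by continuity up to a bounded error, \eqref{eq:average} is needed only for a finite net of vectors $z$. Let $\ell\to\infty$.
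\end{proof}

\subsection{Proof of Proposition \ref{prop:segments}}

Fix $\ell$, and let $R$ be large in terms of $\ell$. We have
\[
\Ad(a_{t}^{-1})z=\sum_{\beta}e^{\beta(\log a_{t})}\pr_{\beta}z.
\]
Two nonzero terms, indexed by $\beta\ne\beta'$, have norms within a factor $R$ of each other only if $(\beta-\beta')(\log a_{t})$ lies in a certain interval of length $2\log R$. By (R2), the probability of this tends to $0$ as $t\to\infty$, uniformly in the interval and in $k$.

Hence, with high probability, $\Ad(a_{t}^{-1})z$ has norm at least $1$, and its direction is within $O(1/R)$ of a unit vector in a single root space. On this event, \eqref{eq:long}, continuity up to a bounded error, and Lemma \ref{lem:root} give
\[
\Phi_{\ell}\big(\Ad(a_{t}^{-1})\rho_{z},k_{t}\big)\ge(h_{I}+\eta)\ell-o(\ell).
\]
Insert this in Lemma \ref{lem:multi}, let $n\to\infty$, and then let $\ell\to\infty$.\qed

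\section{The entropy increase result}\label{sec:increase}

Let $\cQ$ be a partition of $\fz$ into unit cubes. For $a\in A$ and $\theta\in\mathcal{M}(\fz)$, set $H_{a}(\theta):=H(\Ad(a^{-1})\theta,\cQ)$. Thus $H_{e^{n\sigma}}$ measures entropy at resolution $e^{-n\chi_{\beta}}$ along $\fu_{\beta}$. Note that
\begin{equation}\label{eq:lip}
|H_{a}(\theta)-H_{b}(\theta)|=O(1+|\log a-\log b|).
\end{equation}

\begin{thm}\label{thm:increase}
Assume \eqref{eq:star}. For each $\epsilon>0$ there is $\delta>0$ such that, for all large $n$, all $k\in K$ and all $\theta\in\mathcal{M}(\fz)$,
\[
H_{e^{n\sigma}}(\theta)-H_{1}(\theta)\ge\epsilon n\quad\text{implies}\quad F_{n}(\theta,k)\ge(h_{I}+\delta)n.
\]
\end{thm}

As in \cite{Ho}, we first prove a gain for a high convolution power of $\theta$, and then use Lemma \ref{lem:KV}.

\subsection{Convolution powers contain segments}

Given $\vartheta\in\mathcal{M}(\fz)$, choose a cube of $\cQ$ according to $\vartheta$, and let $w,w'$ be independent samples from $\vartheta$ conditioned on that cube. For $R>1$, set
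\[
V_{R}(\vartheta):=\mathbb{P}\{|w-w'|\ge1/R\}.
\]

\begin{lem}\label{lem:power}
Given $c>0$, $R>1$ and $\ell\ge1$, there are $T>0$ and $q\ge1$ such that, whenever $V_{R}(\vartheta)\ge c$ and $k\in K$,
\[
\Phi_{\ell}\big(\Ad(e^{T\sigma})\vartheta^{*q},k\big)\ge\tfrac{3}{4}F_{\ell}(k)+\tfrac{1}{4}\inf_{|z|=1}F_{\ell}(\rho_{z},k)-O(1).
\]
\end{lem}

\begin{proof}
Let $D$ be the diameter of a unit cube. Since $\Ad(e^{T\sigma})$ contracts $\fz$, we can choose $T$ so that perturbing a random vector by at most $D+1$, before applying $\Ad(e^{T\sigma})$, changes $\Phi_{\ell}$ by $O(1)$. Let $p$ be a large integer in terms of $R$ and $T$, and let $q$ be large in terms of $p$ and $c$.

Take $q$ independent copies $(w_{i},w_{i}')$ of $(w,w')$, and set $v_{i}:=w_{i}'-w_{i}$. If $b_{1},\dots,b_{q}$ are independent fair bits, then $\sum_{i}(w_{i}+b_{i}v_{i})$ has law $\vartheta^{*q}$. With probability at least $1/2$, at least $cq/2$ of the $v_{i}$ have norm in $[1/R,D]$. In that case $p$ of them lie within $1/p$ of a single vector $v$ with $1/R\le|v|\le D$.

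Condition on all the pairs, and on the bits other than these $p$. The sum is then within $D+1$ of a constant plus $(B+\tau)v$. Here $B$ is binomial with parameters $(p,1/2)$, and $\tau$ is independent and uniform on $[0,1]$.

The number $x:=|\Ad(e^{T\sigma})v|^{-1}$ is bounded in terms of $R$ and $T$. The density of $B+\tau$ is unimodal, with maximum $O(p^{-1/2})$. Divide $\mathbb{R}$ into intervals of length $x$, and on each of them replace the density by its infimum. This removes mass $O(xp^{-1/2})\le1/2$. What remains is a mixture of uniform measures on intervals of length $x$.

Altogether, a part of $\Ad(e^{T\sigma})\vartheta^{*q}$ of mass $1/4$ is, up to the allowed perturbation, a mixture of translates of measures $\rho_{z}$ with $|z|=1$. Apply \eqref{eq:trivial} to the remaining part, and use concavity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:increase}}

Let $j$ be a large integer in terms of $\epsilon$. Choose $R=e^{O(j)}$ so that $\|\Ad(a_{j}^{\pm1})\|\le R$ for all possible values of $a_{j}$. If $a$ is such a value and $\vartheta\in\mathcal{M}(\fz)$, then
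\begin{equation}\label{eq:pairs}
H_{a}(\vartheta)-H_{1}(\vartheta)\le H\big(\cQ(\Ad(a^{-1})w)\mid w'\big)=O\big(1+jV_{R}(\vartheta)\big).
\end{equation}
The inequality holds because conditioning on $w'$ has the same effect on $w$ as conditioning on $\cQ(w)$. For the second estimate, note that given $w'$ there are $O(1)$ possible cubes if $|w-w'|<1/R$, and $e^{O(j)}$ in any case.

Let $\ell$ and $T$ be constants to be chosen below. Set $b_{t}:=a_{t}e^{T\sigma}$ and $\theta_{t}:=\Ad(b_{t}^{-1})\theta$. By \eqref{eq:pairs},
\[
H_{b_{t+j}}(\theta)-H_{b_{t}}(\theta)\le O\big(1+jV_{R}(\theta_{t})\big).
\]
Sum over $0\le t<n$ and take expectations. The left side telescopes. By \eqref{eq:lip}, Lemma \ref{lem:track} and the assumption on $\theta$, it is at least $j\epsilon n-o(n)$. As $j$ is large, there is $c>0$ such that, for large $n$,
\begin{equation}\label{eq:many}
\frac{1}{n}\sum_{t<n}\mathbb{P}\{V_{R}(\theta_{t})\ge c\}\ge c.
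\end{equation}
The constant $c$ depends on $\epsilon$, but not on $\ell$ or $T$.

Now take $\ell$ large in terms of $c$ and $\eta$, and let $T,q$ be given by Lemma \ref{lem:power}. We have $\Ad(a_{t}^{-1})\theta^{*q}=\Ad(e^{T\sigma})\theta_{t}^{*q}$. Hence Lemma \ref{lem:power}, \eqref{eq:trivial}, and Propositions \ref{prop:hI} and \ref{prop:segments} yield
\[
\Phi_{\ell}\big(\Ad(a_{t}^{-1})\theta^{*q},k_{t}\big)\ge\big(h_{I}+\tfrac{\eta}{4}1_{\{V_{R}(\theta_{t})\ge c\}}\big)\ell-o(\ell).
\]
By Lemma \ref{lem:multi} and \eqref{eq:many}, for large $n$ we get $F_{n}(\theta^{*q},k)\ge(h_{I}+c\eta/8)n$. Finally, Lemma \ref{lem:KV} and Proposition \ref{prop:hI} give
\[
qF_{n}(\theta,k)\ge(qh_{I}+c\eta/8)n-o(n).
\]
The theorem follows with $\delta:=c\eta/(16q)$.\qed

\section{Proof of the main result}\label{sec:main}

\subsection{Preparations for the proof}

The first lemma is the only place where the Diophantine condition enters.

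\begin{lem}\label{lem:sep}
Suppose that $\mu$ is Diophantine. Let $\beta\in\Sigma$, and let $k_{0}\in K$ be random with a stationary law. There is $C>0$ such that, as $n\to\infty$ through the integers from Definition \ref{def:dio}, the following holds with high probability. For all distinct $W,W'\in\supp\mu^{*n}$, the points $(k_{0}W)^{-1}Q_{\beta}$ and $(k_{0}W')^{-1}Q_{\beta}$ of $G/Q_{\beta}$ are at distance at least $e^{-Cn}$.
\end{lem}

\begin{proof}
Realize $G/Q_{\beta}$ in $\mathbb{P}(V)$, where $V$ is a faithful representation of the simple factor $G'$ that is not contained in $Q_{\beta}$. For $T\in\mathrm{End}(V)$, let $N(T)$ be the supremum of $\|v\wedge Tv\|$ over unit vectors $v$ with $\mathbb{R}v\in G/Q_{\beta}$. This is a seminorm. Since $G/Q_{\beta}$ is connected and spans $V$, it vanishes only on scalars.

The group $G'$ is closed in $\mathrm{SL}(V)$ and does not contain $-1$. Hence, for $\gamma\in G'$, the number $N(\gamma)$ is at least a constant times $\min\{1,d(\gamma,1)\}$. By Definition \ref{def:dio} it follows that $N(WW'^{-1})\ge e^{-O(n)}$, where the constant may now depend on $c$.

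The point $x=\mathbb{R}v:=k_{0}^{-1}Q_{\beta}$ has the stationary law of the inverted measure. Apply (R4), with $j=2$, to a suitable coordinate of $v\wedge WW'^{-1}v$, and sum over the $e^{O(n)}$ pairs $(W,W')$. If $C'$ is large, we find that with high probability $d(x,WW'^{-1}x)\ge e^{-C'n}$ for all pairs. The lemma follows, because $W^{-1}$ distorts distances by at most $e^{O(n)}$.
\end{proof}

For a nonempty lower set $I$, let $\mathbf{V}$ be the external direct sum of the spaces $\fh_{\beta}^{\perp}$ over the maximal $\beta\in I$. For $u\in U$, define a linear map $T(u):\mathbf{V}\to\fz$ by
\[
T(u)(Z_{\beta})_{\beta}:=\sum_{\beta}\pr_{\beta}\Ad(u^{-1})Z_{\beta}.
\]
For $r\ge0$, let $\cE_{r}$ be the partition of $\mathbf{V}$ into products of cubes, with side $e^{-r\chi_{\beta}}$ in the summand indexed by $\beta$. The next lemma transfers entropy from $\mathbf{V}$ to $\fz$ by evaluating at several independent points, as in \cite[Section 5.2]{RR}.

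\begin{lem}\label{lem:transfer}
For all large $t$, all $k\in K$ and $r\ge0$, and every finitely supported probability measure $\vartheta$ on $\mathbf{V}$,
\[
\E\,H_{e^{r\sigma}}\big(T(u_{t})\vartheta\big)\ge\frac{H(\vartheta,\cE_{r})}{2\dim\mathbf{V}}-O(1).
\]
\end{lem}

\begin{proof}
The map $T(u)$ respects the decompositions indexed by $\beta$, so after rescaling we may take $r=0$. Write $p:=\dim\mathbf{V}$. For each nonzero $\mathbf{Z}\in\mathbf{V}$, the polynomial map $u\mapsto T(u)\mathbf{Z}$ is nonzero, by the definition of $\fh_{\beta}$. By (R4) and Lemma \ref{lem:track}, it is almost surely nonzero at $u_{\infty}$.

Take $p$ independent copies of the walk. As long as the common kernel of the maps $T(u_{\infty}^{(i)})$ is nonzero, each new copy almost surely lowers its dimension. So the joint map $\mathbf{V}\to\fz^{p}$ is almost surely injective. Its law depends continuously on $k$, by Lemma \ref{lem:track}(4). By compactness there is $c>0$ such that, for every $k$, its least singular value exceeds $2c$ with probability at least $3/4$.

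For large $t$, the least singular value of $(T(u_{t}^{(i)}))_{i\le p}$ therefore exceeds $c$ with probability at least $1/2$. On this event,
\[
H(\vartheta,\cE_{0})\le\sum_{i=1}^{p}H_{1}\big(T(u_{t}^{(i)})\vartheta\big)+O(1).
\]
Take expectations.
\end{proof}

\subsection{Proof of Theorem \ref{thm:formula}}

We use induction on $|I|$. The case $I=\emptyset$ and the upper bound are contained in Proposition \ref{prop:hI}. Assume for a contradiction that $h_{I}<\min\{\hrw,\chi(I)\}$. For maximal $\beta\in I$ we have $h_{I\setminus\{\beta\}}\le h_{I}<\hrw$, so the induction hypothesis gives \eqref{eq:star}.

Start the walk at a random point $k_{0}$, which has a stationary law and is independent of the increments. Fix a small $\epsilon>0$, and let $n\to\infty$ through the integers from Definition \ref{def:dio}. Below, $\beta$ ranges over the maximal elements of $I$, and $c_{1},c_{2},C_{1}$ are positive constants which do not depend on $n$.

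\subsubsection*{Step 1: local coordinates}

Subdivide each product of a cell with $K$ into $e^{O(\epsilon n)}$ Borel pieces of diameter at most $e^{-\epsilon n}$, and mark a point in each piece. Let $\cC$ be the piece containing $(s_{n},k_{n})$, and let $(s_{*},k_{*})$ be its marked point. Then $H(\cC\mid k_{0})\le(h_{I}+O(\epsilon))n$, whereas $H(W_{n})\ge\hrw n$. As $\epsilon$ is small,
\begin{equation}\label{eq:hidden}
H(W_{n}\mid\cC,k_{0})\ge\tfrac{1}{2}(\hrw-h_{I})n.
\end{equation}

Let $\tilde{s}_{*}\in UA$ be a lift of $s_{*}$. Lifting $s_{*}^{-1}s_{n}$ to an element near the identity, we obtain $y\in G$ with
\begin{equation}\label{eq:y}
k_{0}W_{n}\in J_{I}\,\tilde{s}_{*}\,y\,k_{*}\qquad\text{and}\qquad|\log y|=O(e^{-\epsilon n}).
\end{equation}
For each $\beta$, the inverse function theorem gives $y=e^{Z_{\beta}'}e^{Z_{\beta}}$, where $Z_{\beta}'\in\fh_{\beta}$ and $Z_{\beta}\in\fh_{\beta}^{\perp}$ have norm $O(e^{-\epsilon n})$. Set $\mathbf{Z}:=(Z_{\beta})_{\beta}\in\mathbf{V}$.

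\subsubsection*{Step 2: the choice of scale}

Set
\[
t_{0}:=\lfloor\epsilon n/\chi_{+}\rfloor,\qquad\epsilon':=\epsilon\chi_{-}/\chi_{+},\qquad L:=\lfloor\epsilon'n/(2\chi_{+})\rfloor.
\]
The variable $\cE_{t_{0}}(\mathbf{Z})$ takes $O(1)$ values. On the other hand, by \eqref{eq:y} and Lemma \ref{lem:h},
\[
(k_{0}W_{n})^{-1}Q_{\beta}=k_{*}^{-1}e^{-Z_{\beta}}Q_{\beta}.
\]
So by Lemma \ref{lem:sep} there is $C_{1}$ such that, for $r\ge C_{1}n$, the triple $(k_{0},\cC,\cE_{r}(\mathbf{Z}))$ determines $W_{n}$ with high probability. By \eqref{eq:hidden}, (H3) and the chain rule, there is an integer $t\in[t_{0},C_{1}n]$ with
\begin{equation}\label{eq:window}
H\big(\cE_{t+L}(\mathbf{Z})\mid\cA_{0}\big)\ge c_{1}L,
\end{equation}
where $\cA_{0}$ is generated by $k_{0}$, $\cC$ and $\cE_{t}(\mathbf{Z})$.

Choose an $\cA_{0}$-measurable $\overline{W}\in\supp\mu^{*n}$ which, for the given $k_{0}$, produces the same $\cC$ and $\cE_{t}(\mathbf{Z})$ as $W_{n}$. A bar will indicate that $W_{n}$ has been replaced by $\overline{W}$, while $g_{n+1},g_{n+2},\dots$ are kept. Thus $|Z_{\beta}-\bar{Z}_{\beta}|=O(e^{-t\chi_{\beta}})$. Let $\cA$ be generated by $\cA_{0}$ and $g_{n+1},\dots,g_{n+t}$.

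\subsubsection*{Step 3: linearization}

Write $k_{*}g_{n+1}\cdots g_{n+j}=u_{j}^{*}a_{j}^{*}k_{j}^{*}$, and set
\[
z:=T(u_{t}^{*})(\mathbf{Z}-\bar{\mathbf{Z}})\in\fz.
\]
We claim that, with high probability,
\begin{equation}\label{eq:drift}
d\big(s_{n+j},\,s_{*}e^{z}s_{*}^{-1}\bar{s}_{n+j}\big)=O(1)\qquad\text{for }j\in\{t,t+L\}.
\end{equation}

By Lemma \ref{lem:track} we may assume, for both values of $j$, that
\[
\log a_{j}^{*}=j\sigma+o(n),\qquad\|\Ad(u_{j}^{*})^{\pm1}\|\le e^{o(n)},\qquad|\log((u_{t}^{*})^{-1}u_{j}^{*})|\le e^{-t\chi_{-}+o(n)}.
\]
Then $(u_{j}^{*})^{-1}yu_{j}^{*}$ is close to the identity, so it equals $up$ with $u\in U$ and $p\in P$ close to the identity. Since $a_{j}^{*}\in A^{+}$, the element $(a_{j}^{*})^{-1}pa_{j}^{*}$ is bounded. By \eqref{eq:y},
\begin{equation}\label{eq:approx}
d\big(s_{n+j},\,s_{*}\pi_{I}(yu_{j}^{*})a_{j}^{*}\big)=O(1),
\end{equation}
and the same holds with bars. It remains to estimate
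\[
D:=\log\big(\pi_{I}(\bar{y}u_{j}^{*})^{-1}\pi_{I}(yu_{j}^{*})\big).
\]

Fix $\beta$, and set $X:=\Ad(u_{j}^{*})^{-1}Z_{\beta}$ and $\bar{X}:=\Ad(u_{j}^{*})^{-1}\bar{Z}_{\beta}$. By Lemma \ref{lem:h}(1), $\pi_{\beta}(yu_{j}^{*})=\pi_{\beta}(u_{j}^{*})\pi_{\beta}(e^{X})$. Hence, for each $\alpha\preceq\beta$,
\begin{align*}
\pr_{\alpha}D & =\pr_{\alpha}\log\big(\pi_{\beta}(e^{\bar{X}})^{-1}\pi_{\beta}(e^{X})\big)\\
 & =\pr_{\alpha}(X-\bar{X})+O\big((|X|+|\bar{X}|)|X-\bar{X}|\big).
\end{align*}
The second equality is Taylor's formula for a smooth function of $(X,\bar{X})$ that vanishes on the diagonal. Here $|X|,|\bar{X}|\le e^{-\epsilon n+o(n)}$ and $|X-\bar{X}|\le e^{-t\chi_{\beta}+o(n)}$.

If $\alpha\prec\beta$, then $\pr_{\alpha}z=0$, and \eqref{eq:gap} gives $|\pr_{\alpha}D|\le e^{-t\chi_{\alpha}-t\chi_{-}+o(n)}$. If $\alpha=\beta$, then replacing $u_{j}^{*}$ by $u_{t}^{*}$ turns the main term into $\pr_{\beta}z$, with an error of at most $e^{-t\chi_{\beta}-t\chi_{-}+o(n)}$. Since $t\ge t_{0}$, we conclude that
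\[
|\pr_{\alpha}(D-z)|\le e^{-t\chi_{\alpha}-\epsilon'n+o(n)}\quad\text{for all }\alpha\in I.
\]
By the choice of $L$, the vector $\Ad(a_{j}^{*})^{-1}(D-z)$ is therefore bounded. As $z$ is central, $e^{D}=e^{z}e^{D-z}$. Now \eqref{eq:drift} follows from \eqref{eq:approx}.

\subsubsection*{Step 4: the entropy of the displacement}

Let $b$ be the $A$-component of $s_{*}^{-1}\bar{s}_{n+t}$, and set $w:=\Ad(b^{-1})z$. Then $s_{*}e^{z}s_{*}^{-1}\bar{s}_{n+t}=\bar{s}_{n+t}e^{w}$. The variables $b$, $\bar{s}_{n+t}$ and $\bar{k}:=\bar{k}_{n+t}$ are $\cA$-measurable. Moreover, $\log b=t\sigma+o(n)$ with high probability and in mean. Let $\theta$ be the conditional law of $w$ given $\cA$.

With high probability $|w|\le e^{o(n)}$, so $\E\,H_{1}(\theta)=o(n)$ by (H3). Given $\cA_{0}$, the variables $u_{t}^{*}$ and $\mathbf{Z}$ are independent. Thus \eqref{eq:lip}, Lemma \ref{lem:transfer} with $r=t+L$, and \eqref{eq:window} give
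\[
\E\,H_{e^{L\sigma}}(\theta)\ge\frac{c_{1}L}{2\dim\mathbf{V}}-o(n).
\]
The difference $H_{e^{L\sigma}}(\theta)-H_{1}(\theta)$ is always $O(L)$. Hence it is at least $c_{2}L$ with probability at least $c_{2}$. On this event we apply Theorem \ref{thm:increase}, and on its complement we apply \eqref{eq:trivial} and Proposition \ref{prop:hI}. For some $\delta>0$ independent of $n$, we obtain
\begin{equation}\label{eq:gain}
\E\,F_{L}(\theta,\bar{k})\ge(h_{I}+c_{2}\delta)L-o(n).
\end{equation}

\subsubsection*{Step 5: the contradiction}

By \eqref{eq:drift}, with high probability $s_{n+t}$ is within $O(1)$ of $\bar{s}_{n+t}e^{w}$, and $s_{n+t+L}$ is within $O(1)$ of $\bar{s}_{n+t}e^{w}s_{L}'$. Here $s_{L}':=\bar{s}_{n+t}^{-1}\bar{s}_{n+t+L}$ comes from the walk started at $\bar{k}$, and given $\cA$ it is independent of $w$. By (H2) and (H3),
\[
H([s_{n+t}]\mid\cA)=o(n)\qquad\text{and}\qquad H([s_{n+t+L}]\mid\cA)=\E\,F_{L}(\theta,\bar{k})+o(n).
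\]
Since $k_{0}$ is $\cA$-measurable, it follows from \eqref{eq:gain} that
\[
H\big([s_{n+t+L}]\mid[s_{n+t}],k_{0}\big)\ge(h_{I}+c_{2}\delta)L-o(n).
\]
However, by \eqref{eq:back} and Proposition \ref{prop:hI}, the left side equals
\[
H([s_{n+t+L}]\mid k_{0})-H([s_{n+t}]\mid k_{0})+o(n)=h_{I}L+o(n).
\]
As $L$ is comparable to $n$, this is a contradiction.\qed

\subsection{Proof of Theorem \ref{thm:main}}

For $x>0$, the sets $\{\alpha:\chi_{\alpha}\le x\}$ and $\{\alpha:\chi_{\alpha}<x\}$ are lower sets by \eqref{eq:gap}. Let $x$ be the least of the numbers $\chi_{\beta}$ for which $\chi(\{\alpha:\chi_{\alpha}\le x\})\ge\hrw$, or let $x:=\chi_{+}$ if there is none. Set
\[
I:=\{\alpha:\chi_{\alpha}\le x\},\qquad I':=\{\alpha:\chi_{\alpha}<x\},\qquad\Delta:=\sum_{\alpha\in I'}m_{\alpha}(x-\chi_{\alpha}).
\]
Then $\chi(I')\le\hrw$. By Theorem \ref{thm:formula} and the definition of $\dim_{L}\mu$,
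\begin{equation}\label{eq:dimL}
h_{I'}=\chi(I')\qquad\text{and}\qquad\dim_{L}\mu=\frac{h_{I}+\Delta}{x}=\min\Big\{\frac{\hrw+\Delta}{x},\dim G/P\Big\}.
\end{equation}

Start the walk at $k=1$, so that $u_{\infty}P$ has law $\nu$. Partition $G/P$ into sets comparable to balls of radius $e^{-nx}$, and let $Y$ be the set containing $u_{\infty}P$. By (R5),
\begin{equation}\label{eq:split}
nx\dim\nu+o(n)=H(Y)=\mathrm{I}(Y;W_{n})+H(Y\mid W_{n}).
\end{equation}
By \eqref{eq:cocycle}, $u_{\infty}=u_{n}a_{n}u_{\infty}'a_{n}^{-1}$. The variables $u_{n}$, $u_{\infty}$ and $u_{\infty}'$ are tight.

\subsubsection*{The upper bound}

With high probability, $|\pr_{\alpha}\log(u_{n}^{-1}u_{\infty})|\le e^{-n\chi_{\alpha}+o(n)}$ for all $\alpha$. Given $W_{n}$, this leaves $e^{n\Delta+o(n)}$ possibilities for $Y$. Also $\mathrm{I}(Y;W_{n})\le H(W_{n})$. By (H3) and \eqref{eq:split}, we get $x\dim\nu\le\hrw+\Delta$. Hence $\dim\nu\le\dim_{L}\mu$.

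\subsubsection*{The lower bound}

Choose $\hat{u}\in U$, as a function of $Y$, with $\hat{u}P\in Y$. Set $v:=a_{n}^{-1}(\hat{u}^{-1}u_{\infty})a_{n}$. With high probability $|\log(\hat{u}^{-1}u_{\infty})|\le e^{-nx+o(n)}$, and so
\begin{equation}\label{eq:v}
|\pr_{\alpha}\log v|\le e^{-n(x-\chi_{\alpha})+o(n)}\quad\text{for all }\alpha\in\Sigma.
\end{equation}

We have $u_{n}a_{n}=\hat{u}a_{n}v(u_{\infty}')^{-1}$. By \eqref{eq:v}, the image of $v$ in $U_{I}$ has size at most $e^{o(n)}$. Thus, with high probability, $Y$ determines the cell $[s_{n}]$ of $S_{I}$ up to $e^{o(n)}$ possibilities. By (H3) and Proposition \ref{prop:hI},
\begin{equation}\label{eq:first}
\mathrm{I}(Y;W_{n})\ge\mathrm{I}(Y;[s_{n}])\ge h_{I}n-o(n).
\end{equation}

Next, work in $S_{I'}$, and set $\ell:=\lceil4n\chi_{+}/\chi_{-}\rceil$. We have $u_{\infty}'=(a_{n}^{-1}u_{n}^{-1}\hat{u}a_{n})v$, and the first factor is a function of $(W_{n},Y)$. So by \eqref{eq:v}, with high probability the image of $u_{\infty}'$ in $U_{I'}$ lies in a left translate $E$ of $\exp\mathcal{B}$ which is determined by $(W_{n},Y)$. Here $\mathcal{B}$ is a box centered at $0$, with side $e^{-n(x-\chi_{\alpha})+o(n)}$ along $\fu_{\alpha}$.

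By Lemma \ref{lem:track}(3), with high probability the image of $u_{\ell}'$ lies in $EB_{\ell}$. The radius of $B_{\ell}$ is much smaller than every side of $\mathcal{B}$, so
\[
\vol(EB_{\ell}B_{\ell})\le\vol(\exp2\mathcal{B})=e^{-n\Delta+o(n)}.
\]
By Lemma \ref{lem:count} and (H3), $H([s_{\ell}']\mid W_{n},Y)\le\chi(I')\ell-n\Delta+o(n)$. On the other hand, Proposition \ref{prop:hI} and \eqref{eq:dimL} give $H([s_{\ell}']\mid W_{n})\ge\chi(I')\ell-o(n)$. Subtracting,
\[
H(Y\mid W_{n})\ge n\Delta-o(n).
\]
Together with \eqref{eq:dimL}, \eqref{eq:split} and \eqref{eq:first}, this gives $\dim\nu\ge\dim_{L}\mu$.\qed

\subsection{Proof of Corollary \ref{cor:anosov}}

The upper bound is the usual covering argument (compare \cite{PSW}). By the Morse lemma of \cite{KLP}, there is a compact set $\Omega\subset U$ such that, for all large $n$, the sets $k_{\gamma}e^{\kappa(\gamma)}\Omega P$ with $|\gamma|=n$ cover $\Lambda_{\Gamma}$. Each of them lies in a box with $m_{\alpha}$ sides of length $O(e^{-\alpha(\kappa(\gamma))})$ for each $\alpha$. Its $s$-dimensional Hausdorff content is therefore $O(e^{-\psi_{s}(\kappa(\gamma))})$. Hence $\dim_{H}\Lambda_{\Gamma}\le s_{\Gamma}$. In this proof the implicit constants may depend on $\Gamma$ and on the fixed data chosen below.

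Now let $s<s_{\Gamma}$. By the Anosov property and the pigeonhole principle, there are $\epsilon>0$, vectors $v_{j}\to\infty$ in $\mathfrak{a}^{+}$, and sets $\cG_{j}\subset\Gamma$ such that
\[
\kappa(\gamma)=v_{j}+O(1)\text{ for }\gamma\in\cG_{j},\qquad\text{and}\qquad\log|\cG_{j}|\ge\psi_{s}(v_{j})+\epsilon|v_{j}|.
\]
We may also assume that $k_{\gamma}\to k$ and $l_{\gamma}\to l$ uniformly over $\gamma\in\cG_{j}$. By Zariski density there is $f\in\Gamma$ with $lfk\in UP$. Let $D$ be a small closed ball around $kP$ with $lfD\subset UP/P$. For large $j$, each $\gamma f$ with $\gamma\in\cG_{j}$ maps $D$ into itself, and its Iwasawa cocycle on $D$ is $v_{j}+O(1)$.

Suppose that $\gamma fD$ meets $\gamma'fD$, where $\gamma,\gamma'\in\cG_{j}$. Then $k_{\gamma}e^{v_{j}}uP=k_{\gamma'}e^{v_{j}}u'P$ for some bounded $u,u'\in U$. So
\[
p:=(k_{\gamma}e^{v_{j}}ue^{-v_{j}})^{-1}(k_{\gamma'}e^{v_{j}}u'e^{-v_{j}})
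\]
is a bounded element of $P$. Therefore $e^{-v_{j}}pe^{v_{j}}$ is bounded, and so is $\gamma^{-1}\gamma'$. Since $\Gamma$ is discrete, after shrinking $\cG_{j}$ by a bounded factor we may assume that the sets $\gamma fD$ are disjoint.

The semigroup $\Gamma_{D}:=\{g\in\Gamma:gD\subset D\}$ generates $\Gamma$ as a group. Indeed, if $g\in\Gamma$ and $lfgk\in UP$, then $\gamma f$ and $\gamma fg\gamma f$ belong to $\Gamma_{D}$ for $\gamma\in\cG_{j}$ and large $j$. By Zariski density, every element of $\Gamma$ is a product of two such elements $g$. Fix a finite generating set $\mathcal{F}\subset\Gamma_{D}$ of $\Gamma$ which contains the identity.

Let $\mu_{j}$ be the law of $\gamma fg$, where $\gamma\in\cG_{j}$ and $g\in\mathcal{F}$ are independent and uniform. Its support generates $\Gamma$. By the Anosov property, the projection of $\Gamma$ to each simple factor has discrete image and finite kernel. By Zariski density the kernel is central, and hence trivial. So $\mu_{j}$ is Diophantine.

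If the factors from $\mathcal{F}$ in a product of increments are known, then by disjointness the product determines the factors from $\cG_{j}$. Thus the random walk entropy of $\mu_{j}$ is at least $\log|\cG_{j}|$. Since $D$ is preserved, the Lyapunov vector of $\mu_{j}$ is $v_{j}+O(1)$. Hence $\dim_{L}\mu_{j}\ge s$ for large $j$. The Furstenberg measure of $\mu_{j}$ is supported on the closed invariant set $\Lambda_{\Gamma}$, and Theorem \ref{thm:main} gives $\dim_{H}\Lambda_{\Gamma}\ge s$.\qed

\end{document}
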